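# Emerton–Gee stacks for proper rigid spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the moduli stack of rank $d$ étale $\varphi$-modules on a proper rigid space $X$ over a $p$-adic field is a Noetherian formal algebraic stack, whose reduced substack is of finite type over $\mathbf F_p$. When $X$ is a point, this is the algebraicity theorem of Emerton and Gee. We also show that the cohomology of a family is a perfect complex, and we obtain a Lefschetz-type formula for the number of mod $p$ representations of $\pi_1(X)$.

**Contents.** 1. Introduction · 2. Families of local systems · 3. Toric charts and cohomology · 4. Lattices of bounded height · 5. Algebraicity · 6. Counting local systems · Appendix A. Descent

## 1. Introduction

Let $K$ be a finite extension of $\mathbf Q_p$. In [EG23], Emerton and Gee assembled the deformation spaces of all $d$-dimensional mod $p$ representations of $G_K$ into one object, the moduli stack of étale $(\varphi,\Gamma)$-modules. Their theory rests on the theorem that this is a Noetherian formal algebraic stack whose reduced substack is of finite type.

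Étale $\varphi$-modules also describe $p$-adic local systems on spaces of higher dimension ([AI08], [KL15], [BS23]). The moduli problem therefore makes sense for any proper variety over $K$, and one can ask whether it is still algebraic. In this article we show that it is, for every proper rigid space.

Let $A$ be a discrete ring in which $p$ is nilpotent. For an affinoid perfectoid space $\operatorname{Spa}(S,S^+)$ of characteristic $p$ with pseudouniformizer $\varpi$, put
$$\mathbb A_A(S)=(W(S^+)\otimes A)^\wedge_{[\varpi]}[1/[\varpi]].$$
Let $\mathcal X_{X,d}(A)$ be the groupoid of rank $d$ étale $\varphi$-modules over $\mathbb A_A$ on the $v$-site of $X$ (Definition 2.2). For $X=\operatorname{Spa}K$ this is the Emerton–Gee stack, by [EG23, §2.7]. For finite $A$ it is the groupoid of rank $d$ étale $A$-local systems on $X$.

**Theorem A** (Theorem 5.6). *Let $X$ be a proper rigid space over $K$. Then $\mathcal X_{X,d}$ is a Noetherian formal algebraic stack over $\operatorname{Spf}\mathbf Z_p$, with affine diagonal of finite presentation. Its underlying reduced substack is an algebraic stack of finite type over $\mathbf F_p$.*

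The space $X$ need not be smooth or algebraic, no formal model is used, and $p$ is arbitrary. For connected $X$, the framed deformation rings of the arithmetic fundamental group $\pi_1(X)$ are versal rings of this stack. We do not determine its dimension or its irreducible components, which [EG23] does for a point.

The finite type assertion needs a new argument in positive dimension. Up to unramified twist, $G_K$ has only finitely many irreducible $\overline{\mathbf F}_p$-representations of each dimension, and Emerton and Gee build the reduced stack from these by extensions. This finiteness fails for curves. A Mumford curve of genus $g$ already carries a family parametrized by $[\mathrm{GL}_d^g/\mathrm{GL}_d]$, coming from its Schottky group.

Our second result supplies the deformation theory of the stack.

**Theorem B** (Theorem 3.4). *Let $X$ be proper over $K$, let $A$ be of finite type over $\mathbf Z$, and let $M\in\mathcal X_{X,d}(A)$. Then $R\Gamma(X,M)$ is a perfect complex of $A$-modules with Tor amplitude in $[0,2\dim X+2]$. Its formation commutes with base change to finite type $A$-algebras.*

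Theorem A also has a consequence that does not mention stacks.

**Theorem C** (Theorem 6.1). *Let $X$ be a connected proper rigid space over $K$, or a smooth connected algebraic variety over $K$. There are Weil $p$-numbers $\alpha_1,\dots,\alpha_r$ and integers $n_1,\dots,n_r$ such that, for all $m\ge1$,*
$$\#\operatorname{Hom}_{\rm cont}\bigl(\pi_1(X),\mathrm{GL}_d(\mathbf F_{p^m})\bigr)=\sum_i n_i\alpha_i^m .$$

**Related work.** For a point, Theorems A and B are in [EG23], which builds on [EG21]. Min [Min23] describes that stack by Laurent $F$-crystals. Versions for other groups and for analytic coefficients are studied in [Min24] and [Mik26], again over a point. We know of no earlier algebraicity theorem for this moduli problem in positive dimension. Wang-Erickson [WE18] constructs moduli of continuous representations of profinite groups, on which the residual semisimplification is locally constant. Oh and Shimizu [OS25] construct moduli of crystals on varieties over finite fields. For finite $A$ and smooth $X$, Theorem B follows from Scholze's finiteness theorem [Sch13]. Our proof uses the Cartan–Serre method as in [Sch13] and [KL16b], together with the operator $\psi$ as in [Her98], [CC98] and [AI08].

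The lattices of §4 are modelled on the weak Wach modules of [EG23], without the requirement of projectivity. The minimal ones are analogues of Blickle's minimal roots [Bli08] and of Colmez's $D^\natural$ [Col10]. We use two techniques that Pentland [Pen26] applies to relative $(\varphi,\Gamma)$-modules: choosing minimal submodules so that they are automatically compatible, and proving local freeness through invariance of Fitting ideals.

**Overview of the proofs.** Descent reduces us to smooth $X$. On a toric chart, a mod $p$ family is a $(\varphi,\Gamma)$-module over an imperfect ring, and restriction to a relatively compact subchart is a compact operator. This gives Theorem B, and with it the diagonal and the deformation theory.

Artin's method does not apply to $\mathcal X_{X,d}$ itself, because formal families need not be effective. We cut out a closed substack $\mathcal Y$ by requiring lattices of bounded height on which a fixed open subgroup of $\Gamma$ acts nearly trivially. Among such lattices there is a minimal one, and minimal lattices surject onto each other along a formal family. Their inverse limit algebraizes the family (Proposition 5.2), and it follows that $\mathcal Y$ is algebraic of finite type.

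Proposition 4.4 shows that one choice of bounds works for every rank $d$ local system over every finite field. We prove it at the Shilov points of the charts, where a local system is an extension of at most $d$ tame pieces. So $\mathcal X_{X,d}$ is a formal thickening of $\mathcal Y$, and we finish by extending an atlas of $\mathcal Y$ to its infinitesimal neighborhoods.

**Notation.** A *coefficient ring* is a discrete commutative ring in which $p$ is nilpotent, and "finite type" means over $\mathbf Z$. We write $\mathbf F$ for a finite field of characteristic $p$, and put $F=\mathbf Q_p(\zeta_{p^2})$. Closed substacks are always of finite presentation. Formal algebraic stacks are as in [Eme].

## 2. Families of local systems

In this section we define the moduli problem and record its formal properties.

A *Frobenius ring* is a ring $B=B^+[1/\varpi]$, where $B^+$ is $\varpi$-complete and $\varpi$-torsionfree and has an endomorphism $\varphi$ with $\varphi(\varpi)=\varpi^p$. Let $\Phi(B)$ be the category of finite projective $B$-modules $M$ with an isomorphism $\varphi^*M\simeq M$. A *lattice* in $M$ is an open bounded $B^+$-submodule. We put $C_\varphi(M)=[M\xrightarrow{\varphi-1}M]$, in degrees $0$ and $1$. The next lemma is a general form of arguments in [EG21] and [EG23].

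**Lemma 2.1.**

1. *Every object of $\Phi(B)$ is a direct summand of one whose underlying module is free.*
2. *If $\mathfrak M\subset M$ is a lattice and $j\gg0$, then $\varphi(\varpi^j\mathfrak M)\subset\varpi^{j+1}\mathfrak M$, so $\varphi-1$ is a homeomorphism of $\varpi^j\mathfrak M$.*
3. *Suppose $B^+$ is the completion of a filtered colimit of such rings $B_i^+$, with the same $\varpi$. Then $\varinjlim\Phi(B_i)\simeq\Phi(B)$. For an object $M_i\in\Phi(B_i)$ with base changes $M_j$ and $M$, the map $\varinjlim_j C_\varphi(M_j)\to C_\varphi(M)$ is a quasi-isomorphism.*

*Proof.* Choose $N$ with $L=M\oplus N$ free. Then $M\oplus\varphi^*N\simeq L$, so $N\oplus L\simeq L\oplus\varphi^*N\simeq\varphi^*(N\oplus L)$. Adding $N\oplus L$ to $M$ proves (1). Part (2) holds because $\varphi(\mathfrak M)$ is bounded.

In (3) it suffices to treat free modules. By (2), the complex $C_\varphi(B^r)$ is quasi-isomorphic to $C_\varphi((B/\varpi^jB^+)^r)$ for large $j$, and the latter commutes with the colimit. This gives the last assertion. Applied to internal Homs, it gives full faithfulness.

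Let $P\in \mathrm{GL}_r(B)$ be a Frobenius matrix, and suppose $P^{\pm1}$ have entries in $\varpi^{-c}B^+$. Approximating both modulo $\varpi^{3c+1}$, we find for large $i$ a matrix $P'\in\mathrm{GL}_r(B_i)$ with $P'\equiv P \bmod \varpi^{3c+1}$ and the same bounds. Put $\theta(u)=P\varphi(u)P'^{-1}$. Then $\theta(1)\equiv1\bmod\varpi^{2c+1}$, and $\theta$ is contracting on matrices divisible by $\varpi^{2c+1}$. So $\theta^k(1)$ converges to an invertible matrix $u$ with $uP'=P\varphi(u)$. This proves essential surjectivity. ∎

The formula for $\mathbb A_A(S)$ defines $\mathbb A_N(S)$ for any abelian group $N$ killed by some $p^a$. It is independent of $\varpi$, and $S^+$ may be replaced by any perfect ring of definition. It is exact in $N$, since $W_a(S^+)/[\varpi]^j$ is flat over $\mathbf Z/p^a$. The Witt vector Frobenius makes $\mathbb A_A(S)$ a Frobenius ring, with $\varphi$ acting $A$-linearly.

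**Definition 2.2.** For a rigid space $X$ and a coefficient ring $A$, the category of *families* is
$$\operatorname{Loc}(X,A)=\varprojlim_{\operatorname{Spa}(S,S^+)\to X^\diamond}\Phi(\mathbb A_A(S)).$$
The groupoid of families of rank $d$ is $\mathcal X_{X,d}(A)$. For an $A$-module $N$ we put $M_N=M\otimes_{\mathbb A_A}\mathbb A_N$ and $R\Gamma(X,M_N)=R\Gamma_v(X^\diamond,C_\varphi(M_N))$.

By Proposition A.1, families satisfy $v$-descent, and the sheaves $M_N$ are acyclic on affinoid perfectoids.

**Proposition 2.3.**

1. *$A\mapsto\operatorname{Loc}(X,A)$ is an fpqc stack. It commutes with filtered colimits if $X$ is quasicompact and quasiseparated.*
2. *It carries $A_1\times_{A_0}A_2$ to the fiber product of categories whenever $A_1\to A_0$ is surjective.*
3. *If $A$ is finite, it is the category of étale local systems of finite projective $A$-modules, and $R\Gamma(X,M)$ is étale cohomology.*

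*Proof.* We use the Drinfeld–Mathew theorem [Mat22, Theorem 5.8]: finite projective $B^+[1/\varpi]$-modules descend along $\varpi$-completely faithfully flat maps $B^+\to B'^+$. This gives the stack property. If $X$ is quasicompact and quasiseparated, $v$-descent writes $\operatorname{Loc}(X,A)$ as a finite limit of categories $\Phi(\mathbb A_A(S))$, and Lemma 2.1(3) applies to each.

Part (2) is Milnor patching, since $\mathbb A_N$ is exact in $N$. For finite $A$ we have $\mathbb A_A(S)=W(S)\otimes A$. Then (3) is Katz's correspondence, that is, Lang's theorem for $\mathrm{GL}_d(W(-)\otimes A)$, together with the Artin–Schreier–Witt sequence. ∎

## 3. Toric charts and cohomology

Here we describe mod $p$ families locally by $(\varphi,\Gamma)$-modules and prove Theorem B.

### 3.1. Toric charts

A *chart* is an affinoid $U$ with a map to $\operatorname{Spa}F\langle T_1^{\pm1},\dots,T_n^{\pm1}\rangle$ that is a composite of rational embeddings and finite étale maps. Adjoining all $p$-power roots of unity and of the $T_i$ gives an affinoid perfectoid torsor $U_\infty\to U$ under $\Gamma=(1+p^2\mathbf Z_p)\ltimes\mathbf Z_p^n$. Write $S=\mathcal O(U_\infty)^\flat$.

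Étale sites are invariant under tilting and completed perfection. So $S$ is the completed perfection of a $\Gamma$-stable affinoid algebra $E$ that is étale over
$$\mathbf F_p(\!(\varpi)\!)\langle t_1^{\pm1},\dots,t_n^{\pm1}\rangle;$$
see [KL16a, §7]. Put $t_0=q=1+\varpi$. The element $(a,b_1,\dots,b_n)\in\Gamma$ acts by $q\mapsto q^a$ and $t_i\mapsto q^{b_i}t_i$. In particular $\gamma(\varpi)/\varpi\equiv1\bmod\varpi^3$.

The ring $E^\circ$ of power-bounded elements is normal and topologically of finite type over $\mathbf F_p[\![\varpi]\!]$. Hence $\Gamma$ acts on each $E^\circ/\varpi^j$ through a finite quotient. For an $\mathbf F_p$-algebra $A$, put $E_A^+=(E^\circ\otimes A)^\wedge_\varpi$ and $E_A=E_A^+[1/\varpi]$. This is a Frobenius ring, and a closed subring of $\mathbb A_A(S)$.

Let $\Sigma_m=\{0,\dots,p^m-1\}^{n+1}$. The elements $t_0,\dots,t_n$ form a $p$-basis of $E$. So each $D\in\Phi(E_A)$ has topological decompositions
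$$D=\bigoplus_{\alpha\in\Sigma_m}t^\alpha\varphi^m(D).\tag{3.1}$$
Define $\psi_\alpha$ by $z=\sum_{\alpha\in\Sigma_1}t^\alpha\varphi(\psi_\alpha z)$, and put $\psi=\psi_0$. These maps are $A$-linear, continuous and bounded, and $\psi_\alpha(\varphi(f)z)=f\psi_\alpha(z)$.

A *$(\varphi,\Gamma)$-module* is an object of $\Phi(E_A)$ with a continuous semilinear $\Gamma$-action commuting with $\varphi$. It has a $\Gamma$-stable lattice, namely the span of the orbits of a finite set of generators. The operator $\psi$ commutes with $\Gamma$, because $\Gamma$ acts by automorphisms on the group of monomials $q^{\mathbf Z_p}t_1^{\mathbf Z}\cdots t_n^{\mathbf Z}$.

For $m\ge2$, let $\gamma_{m,i}\in\Gamma$ multiply $t_i$ by $q^{p^m}$ and fix the other $t_j$, where $0\le i,j\le n$. These elements generate an open normal subgroup $\Gamma_m$. The groups $\Gamma$ and $\Gamma_m$ are uniform pro-$p$ groups, and $\Gamma_{m+j}$ is the set of $p^j$th powers in $\Gamma_m$. The group $\Gamma_m$ preserves each summand of (3.1), with
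$$\gamma_{m,i}\bigl(t^\alpha\varphi^m(z)\bigr)=t^\alpha\varphi^m\bigl(q^{\alpha_i}\gamma_{m,i}z\bigr).\tag{3.2}$$

**Lemma 3.1.** *For every $\mathbf F_p$-algebra $A$, there is a tensor equivalence $D_U$ from $\operatorname{Loc}(U,A)$ to $(\varphi,\Gamma)$-modules over $E_A$, and $R\Gamma(U,M)\simeq R\Gamma_{\rm cont}(\Gamma,C_\varphi(D_U(M)))$. Both are compatible with change of $A$ and with rational localization of $U$.*

*Proof.* The values of $\mathbb A_A$ on the Čech nerve of $U_\infty\to U$ are the rings of continuous functions $\Gamma^j\to\mathbb A_A(S)$. By Proposition A.1, the lemma holds with $\mathbb A_A(S)$ in place of $E_A$.

The ring $\mathbb A_A(S)$ is the completed colimit of $E_A\xrightarrow{\varphi}E_A\xrightarrow{\varphi}\cdots$. Each transition functor $\varphi^*$ is isomorphic to the identity. On $C_\varphi(D)$ it induces the map $\varphi$, which is homotopic to the identity. Lemma 2.1(3) therefore gives $\Phi(E_A)\simeq\Phi(\mathbb A_A(S))$ and a quasi-isomorphism $C_\varphi(D)\to C_\varphi(M(S))$.

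The $\Gamma$-actions correspond by functoriality, and continuity is the same on both sides because $D$ has the subspace topology. To compare continuous cohomology, divide both complexes by a small $\Gamma$-stable lattice as in Lemma 2.1(2). What remains is a quasi-isomorphism of complexes of discrete $\Gamma$-modules. ∎

For a rational subset $U'\subset U$, we write $U'\Subset U$ if the image of $\mathcal O(U)^\circ$ in $\mathcal O(U')^\circ/\mathcal O(U')^{\circ\circ}$ is integral over $\mathbf F_p$. Inside a proper space, this holds when $U$ contains the closure of $U'$. We write $E'$ for the ring attached to $U'$.

By [Sch13, Lemma 5.3], a smooth proper space over $F$ has arbitrarily long sequences of *nested covers*. These are finite covers by charts with $U_i^{(k+1)}\Subset U_i^{(k)}$, such that $U_i^{(k)}\cap U_j^{(k)}$ is rational in $U_i^{(k)}$. Corresponding finite intersections are again related by $\Subset$.

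**Lemma 3.2.** *If $U'\Subset U$, the image of $E^\circ$ in $E'^\circ/\varpi^j$ is finite for every $j$.*

*Proof.* The finite levels of $U_\infty$ are finite over $U$, so the integrality condition passes to $U'_\infty\subset U_\infty$, and then to the tilts. Thus the image in question is integral over $\mathbf F_p$. It is also a finitely generated $\mathbf F_p$-algebra. ∎

### 3.2. Finiteness of cohomology

**Proposition 3.3.** *Let $A$ be a finite type $\mathbf F_p$-algebra, $M\in\operatorname{Loc}(U,A)$ and $U'\Subset U$. Then the image of $H^i(U,M)\to H^i(U',M)$ is a finitely generated $A$-module.*

*Proof.* Let $\mathfrak D$ be a $\Gamma$-stable lattice in $D=D_U(M)$. It is finitely generated, since $E_A^+$ is Noetherian. So there is an $m$ with $(\gamma-1)\varpi^j\mathfrak D\subset\varpi^{j+2}\mathfrak D$ for all $j\in\mathbf Z$ and $\gamma\in\Gamma_m$.

We first show that $\ker\psi$ has no continuous $\Gamma$-cohomology. It is the sum of the summands of (3.1) with $\alpha\not\equiv0\bmod p$. By Hochschild–Serre, it suffices to treat one summand and the group $\Gamma_m$. Identify the summand with $D$ and filter it by the $\varpi^j\mathfrak D$. By (3.2), the element $\gamma_{m,i}-1$ raises the filtration by one and acts on the associated graded as $\alpha_i\varpi$. This is invertible for some $i$.

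The graded ring of $\mathbf F_p[\![\Gamma_m]\!]$ is the polynomial ring on the symbols of the $\gamma_{m,i}-1$ [DDMS, Theorem 7.24]. Lift its Koszul resolution of $\mathbf F_p$ to a filtered free resolution. The resulting cochain complex of our summand has a complete exhaustive filtration with acyclic associated graded, so it is acyclic.

Now fix a finite resolution $P_\bullet$ of $\mathbf F_p$ by finite free $\mathbf F_p[\![\Gamma]\!]$-modules, and put
$$L_\varphi=\operatorname{Hom}(P_\bullet,[D\xrightarrow{\varphi-1}D]),\qquad L_\psi=\operatorname{Hom}(P_\bullet,[D\xrightarrow{\psi-1}D]).$$
The terms are finite sums of copies of $D$, and $L_\varphi$ computes $R\Gamma(U,M)$. By the vanishing just proved, $(1,-\psi)$ induces a surjective quasi-isomorphism $L_\varphi\to L_\psi$. We need two properties of $L_\psi$.

First, every class has a representative with entries in a fixed lattice. Indeed $\psi(\varpi^{-j}\mathfrak D)\subset\varpi^{1-j}\mathfrak D$ for all $j\ge j_0$, for some $j_0$. So $\psi-1$ is bijective on $D/\varpi^{-j_0}\mathfrak D$.

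Second, coboundaries are open in cocycles. This holds in $L_\varphi$ by Lemma 2.1(2). The map on cocycles from $L_\varphi$ to $L_\psi$ is a continuous surjection of Polish groups, hence is open.

By Lemma 3.2, the image of $\varpi^{-j_0}\mathfrak D$ in the quotient of $D_{U'}(M)$ by any lattice is a finitely generated $A$-module. The first property on $U$ and the second on $U'$ now give the result. ∎

**Theorem 3.4.** *Let $X$ be proper over $K$, let $A$ be of finite type, and let $M\in\operatorname{Loc}(X,A)$. Then $R\Gamma(X,M)$ is perfect with Tor amplitude in $[0,2\dim X+2]$. Moreover*
$$R\Gamma(X,M)\otimes^L_AN\simeq R\Gamma(X,M_N)$$
*if $N$ is a finitely generated $A$-module or a finite type $A$-algebra.*

*Proof.* We first show that $H^i(X,M_N)$ is finitely generated for every finitely generated module $N$. By exactness in $N$, we may assume that $N=A$ is a domain.

Suppose $X$ is smooth over $F$, and choose $i+2$ nested covers. Let $Q_a^{(k)}$ be the quotient of the Čech complex of the $k$th cover that consists of the Čech degrees at most $a$. Proposition 3.3 applies to each Čech degree. By induction on $a$ and the long exact sequences, $Q_a^{(1)}\to Q_a^{(a+2)}$ has finitely generated image on cohomology. Since $H^i(X,M)$ injects into every $H^i(Q_i^{(k)})$, it is finitely generated.

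In general, resolution of singularities [Tem12, §5.2] gives a proper surjection $X'\to X$ with $X'$ smooth and proper over $F$. It is a $v$-cover, and the terms $X'_a$ of its Čech nerve are proper. The spectral sequence $H^b(X'_a,M)\Rightarrow H^{a+b}(X,M)$ proves finite generation for all proper $X$, by induction on $i$.

Next we show that $H^i(X,M_N)=0$ for $i>2\dim X+2$. By Noetherian induction we may take $N=A/\mathfrak p$ and assume the claim for its proper quotients. If $\mathfrak p$ is maximal, we use Proposition 2.3(3), the bound $2\dim X$ on geometric cohomological dimension [Hub96, §2.8], and $\operatorname{cd}G_K=2$. Otherwise, each maximal ideal $\mathfrak m\supset\mathfrak p$ contains some $f\notin\mathfrak p$. The element $f$ acts surjectively on $H^i(X,M_N)$, so this module vanishes at $\mathfrak m$ by Nakayama's lemma.

The cone of the base change map vanishes for finite free $N$, and it is bounded above uniformly in $N$. By dimension shifting it vanishes for all finitely generated $N$. This gives the Tor amplitude and perfectness. For a finite type algebra, the base change map is a map of perfect complexes and an isomorphism at every closed point. ∎

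### 3.3. Deformation theory

From now on $X$ is proper, and $\mathcal X=\mathcal X_{X,d}$.

**Corollary 3.5.** *For $M,M'\in\operatorname{Loc}(X,A)$, the functors $\operatorname{Hom}(M,M')$ and $\operatorname{Isom}(M,M')$ are affine $A$-schemes of finite presentation.*

*Proof.* We may assume that $A$ is of finite type. Represent $R\Gamma(X,M^\vee\otimes M')$ by a complex $L^\bullet$ of finite projective modules in degrees $\ge0$. Then
$$H^0(X,(M^\vee\otimes M')_N)=\ker(L^0\otimes N\to L^1\otimes N)$$
for finitely generated $N$. This extends to all $N$ by Proposition 2.3(1), applied to the rings $A\oplus N$. So $\operatorname{Hom}(M,M')$ is closed in a vector bundle. The functor $\operatorname{Isom}(M,M')$ is closed in $\operatorname{Hom}(M,M')\times\operatorname{Hom}(M',M)$. ∎

Let $\mathcal Z\subset\mathcal X$ be a closed substack, and let $M\in\mathcal Z(A)$ with $A$ of finite type. An *extension* of $(A,M)$ in $\mathcal Z$ is a square-zero extension $A'\to A$ with finitely generated kernel, together with a lift $M'\in\mathcal Z(A')$ of $M$. A morphism of extensions is a ring map over $A$ with an isomorphism of families lifting the identity. An extension is *weakly initial* if it maps to every extension.

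**Corollary 3.6.** *Weakly initial extensions exist.*

*Proof.* It suffices to treat $\mathcal Z=\mathcal X$, as we can afterwards divide by the ideal of $\mathcal Z$. Represent $R\Gamma(X,\operatorname{End}M)$ by a bounded complex $L^\bullet$ of finite projective modules.

Let $A'\to A$ be square-zero with kernel $N$. On an affinoid perfectoid, the module underlying $M$ lifts uniquely up to isomorphism. The lifts of its Frobenius form a torsor under $(\operatorname{End}M)_N$, on which automorphisms of the lifted module act through $\varphi-1$. By descent and Theorem 3.4, the obstruction to lifting $M$ lies in $H^2(L\otimes N)$, and when it vanishes the lifts form a torsor under $H^1(L\otimes N)$. These descriptions are functorial in $A'$.

Write $A=P/J$ with $P$ a polynomial ring over $\mathbf Z$. Represent the obstruction for $P/J^2$ by $o\in L^2\otimes J/J^2$. The functors
$$N\mapsto\{(f,z)\in\operatorname{Hom}(J/J^2,N)\times(L^1\otimes N):dz=f(o)\},\qquad N\mapsto Z^1(L\otimes N)$$
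are kernels of maps of corepresentable functors. So they are corepresented by finitely generated modules $N_1$ and $N_2$. Let $A_1$ be the pushout of $P/J^2$ along $J/J^2\to N_1$. Its obstruction vanishes, and we choose a lift $M_1$. On $A_1\oplus N_2$ we take the base change of $M_1$, translated by the universal class in $H^1(L\otimes N_2)$.

Given an extension $(A',M')$, lift $P\to A$ to $A'$. The induced map $f$ kills the class of $o$, so we obtain a map $A_1\to A'$. The difference between $M'$ and the base change of $M_1$ is represented by a map $N_2\to N$. Together these give the required morphism. ∎

## 4. Lattices of bounded height

We now introduce the condition that will define an algebraic substack, and we show that it holds uniformly over finite fields. Throughout this section we fix a chart $U$, and $A$ is an $\mathbf F_p$-algebra.

### 4.1. Minimal lattices

Let $v$ be the spectral valuation of $E$, with $v(\varpi)=1$. Extend it to $E_A$ by taking the minimum over coordinates in an $\mathbf F_p$-basis of $A$, and to matrices by taking the minimum over entries. Then $E_A^+=\{v\ge0\}$ and $v(\varphi f)=p\,v(f)$. For $D\in\Phi(E_A)$, let $D^+$ be the set of elements with bounded $\varphi$-orbit. For $D=E_A$ this is $E_A^+$.

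**Lemma 4.1.**

1. *Suppose $D$ is a summand of a free $\varphi$-module with matrix $P$, and $v(P^{-1})\ge-c$ with $c\in\mathbf N$. Then $v\ge-c$ on $D^+$. In particular $D^+$ is a lattice.*
2. *If $\mathfrak D$ is a lattice with $\psi(\varpi^h\mathfrak D)\subset\mathfrak D$, where $h\ge 0$, then $\varpi^{h+1}D^+\subset\mathfrak D$.*

*Proof.* For $z\in D$ we have $v(\varphi z)\le p\,v(z)+c$, so $v(\varphi z)+c\le p(v(z)+c)$. Hence the orbit of $z$ is unbounded if $v(z)<-c$. The module $D^+$ is open by Lemma 2.1(2).

For (2), let $c\ge0$ be least with $\varpi^cD^+\subset\mathfrak D$. If $c\ge h+2$, then $p(c-1)\ge c+h$. So $\varpi^{c-1}z=\psi(\varpi^{p(c-1)}\varphi z)$ lies in $\mathfrak D$ for every $z\in D^+$, a contradiction. ∎

**Definition 4.2.** Let $h\ge0$ and $s\ge2$. An *$(h,s)$-lattice* in a $(\varphi,\Gamma)$-module is a $\Gamma$-stable lattice $\mathfrak D$ such that
$$\varphi(\mathfrak D)\subset\mathfrak D,\qquad\psi_\alpha(\varpi^h\mathfrak D)\subset\mathfrak D\ \ (\alpha\in\Sigma_1),\qquad(\gamma-1)\mathfrak D\subset\varpi\mathfrak D\ \ (\gamma\in\Gamma_s).$$

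We do not require $\mathfrak D$ to be flat over $A$. By Lemma 4.1 and the identity $\gamma^{p^j}-1=(\gamma-1)^{p^j}$, such a lattice satisfies
$$\varpi^{h+1}D^+\subset\mathfrak D\subset D^+,\qquad(\gamma-1)\mathfrak D\subset\varpi^{p^j}\mathfrak D\ \ (\gamma\in\Gamma_{s+j}).\tag{4.1}$$

**Lemma 4.3.** *Let $D$ be a $(\varphi,\Gamma)$-module over $E_A$.*

1. *For any map $A\to A'$, the image of an $(h,s)$-lattice spans an $(h,s)$-lattice in $D_{A'}$.*
2. *If $A\to\prod_jA_j$ is injective and every $D_{A_j}$ has an $(h,s)$-lattice, then so does $D$.*
3. *If $D$ has an $(h,s)$-lattice, it has a smallest one. For a surjection $A\to A'$, the smallest one in $D$ maps onto the smallest one in $D_{A'}$.*

*Proof.* In (1), the $E^+_{A'}$-span of the image is a lattice, and the $A'$-span is dense in it. The operators in Definition 4.2 are continuous and $A'$-linear, so the conditions persist.

For (2), let $\mathfrak D$ be the intersection of the preimages of the given lattices. It is $\Gamma$-stable and satisfies the three inclusions. It contains $\varpi^{h+1}D^+$ by (4.1). To see that it is bounded, take $c$ as in Lemma 4.1(1). The same $c$ works over every $A_j$, so elements of $\mathfrak D$ satisfy $v\ge-c$ over every $A_j$. The map
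$$(E/\varpi^{-c}E^\circ)\otimes A\longrightarrow\prod_j(E/\varpi^{-c}E^\circ)\otimes A_j$$
is injective, so they satisfy $v\ge-c$ over $A$.

For (3), the intersection $\mathfrak D$ of all $(h,s)$-lattices is open by (4.1), so it is an $(h,s)$-lattice. Let $\mathfrak D'$ be the smallest one in $D_{A'}$. The image of $\mathfrak D$ contains $\mathfrak D'$ by (1). The preimage of $\mathfrak D'$ in $\mathfrak D$ is an $(h,s)$-lattice, so it equals $\mathfrak D$. ∎

### 4.2. A uniform bound over finite fields

**Proposition 4.4.** *There are $h$ and $s$, depending only on $U$ and $d$, such that $D^+$ is an $(h,s)$-lattice for every finite field $\mathbf F$ and every $(\varphi,\Gamma)$-module $D$ of rank $d$ over $E_{\mathbf F}$.*

*Proof.* Choose $s_0\ge 2$ such that $\Gamma_{s_0}$ acts trivially on $E^\circ/\varpi^3$. Let $x$ be one of the finitely many primes of $E^\circ$ minimal over $\varpi$. Let $\mathcal O$ be the completed local ring at $x$. It is a discrete valuation ring, with uniformizer $\pi$ and fraction field $\mathbf k$, and we normalize its valuation by $v(\varpi)=1$. Since Frobenius is finite on $E^\circ$, the $t_i$ form a $p$-basis of $\mathbf k$. The group $\Gamma_{s_0}$ acts on $\mathbf k$, with
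$$v(\gamma z-z)\ge v(z)+2.\tag{4.2}$$

Put $D_x=D\otimes_E\mathbf k$. By normality of $E^\circ$, boundedness can be tested at the primes $x$, so $D^+=D\cap\prod_xD_x^+$. As $D^+$ is stable under $\varphi$ and $\Gamma$, it suffices to prove the last two inclusions of Definition 4.2 for each $D_x^+$.

Consider collections of étale $(\varphi,\Gamma_{s_0})$-modules over $\mathbf k$, of arbitrary finite dimensions. Call a collection *uniform* if there are $c$ and $s$ such that every member has a basis with the following properties: the matrix $P$ of $\varphi$ satisfies $v(P^{\pm1})\ge-c$, and the matrix of each $\gamma\in\Gamma_s$ is $1$ modulo $\varpi^2$. Such a basis defines a valuation $v$ on the module. It satisfies (4.2) for $\gamma\in\Gamma_s$, and for each fixed $m$
$$v\Bigl(\sum_{\alpha\in\Sigma_m}t^\alpha\varphi^m(z_\alpha)\Bigr)=p^m\min_\alpha v(z_\alpha)+O(1),\tag{4.3}$$
with a constant independent of the member.

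In a uniform collection, the set of elements with bounded orbit lies between $\{v\ge c\}$ and $\{v\ge-c\}$. So (4.3) gives the required $h$, and iterating (4.2) gives the required $s$. It remains to show that the $D_x$ form a uniform collection. We do this in two steps.

*Step 1. Each $D_x$ has a filtration of length at most $d$ whose graded pieces lie in a fixed uniform collection.*

Let $G$ be the group of automorphisms of $\mathbf k^{\rm sep}$ extending elements of $\Gamma_{s_0}$, and let $H=\operatorname{Gal}(\mathbf k^{\rm sep}/\mathbf k)$. Then $G$ acts on the $d$-dimensional $\mathbf F$-vector space $V=(D_x\otimes\mathbf k^{\rm sep})^{\varphi=1}$, and $D_x=(V\otimes_{\mathbf F_p}\mathbf k^{\rm sep})^H$.

Each $\gamma\in\Gamma_{s_0}$ has a unique extension to the maximal tame extension $\mathbf k^t$ that satisfies (4.2). To construct it, extend $\gamma$ to $\mathcal O^{\rm ur}$ so that it is trivial modulo $\varpi^3$. Then send $\pi^{1/e}$ to $(\gamma\pi/\pi)^{1/e}\pi^{1/e}$, using the root near $1$. Uniqueness holds because no nontrivial element of $\operatorname{Gal}(\mathbf k^t/\mathbf k)$ satisfies (4.2).

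Let $G_1\subset G$ be the normal subgroup of elements that satisfy (4.2) on $\mathbf k^t$. It is an extension of $\Gamma_{s_0}$ by the pro-$p$ group $\operatorname{Gal}(\mathbf k^{\rm sep}/\mathbf k^t)$, so its image in $\mathrm{GL}(V)$ is a $p$-group. Hence $V$ has a $G$-stable filtration of length at most $d$ with $G_1$ acting trivially on each graded piece $W$.

The corresponding piece of $D_x$ has the lattice $(W\otimes_{\mathbf F_p}\mathcal O^t)^H$. By (4.2), the group $\Gamma_{s_0}$ acts trivially on this lattice modulo $\varpi^2$. Let $Y$ express an $\mathcal O$-basis of the lattice in an $\mathbf F_p$-basis of $W$, so that $v(Y)\ge0$. Choose an eigenbasis $(u_j)$ of $W\otimes\overline{\mathbf F}_p$ for tame inertia. For suitable $0\le a_j<1$, the vectors $\pi^{a_j}u_j$ are fixed by inertia, so they lie in the $\mathcal O^{\rm ur}$-span of the lattice. Hence $v(Y^{-1})\ge-1$. The Frobenius matrix $P=Y^{-1}\varphi(Y)$ therefore satisfies $v(P^{\pm1})\ge-p$.

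*Step 2. The extensions $0\to D'\to D\to D''\to0$ with $D'$ and $D''$ in a uniform collection form a uniform collection.*

The modules $N=\operatorname{Hom}_{\mathbf k}(D'',D')$ are uniform, with the same $s$. Choose a linear section $\sigma$ of $D\to D''$. Put $a=\varphi(\sigma)-\sigma$ and $b_\gamma=\gamma(\sigma)-\sigma$ for $\gamma\in\Gamma_s$. These elements lie in $N$, and
$$(\gamma-1)a=(\varphi-1)b_\gamma.\tag{4.4}$$
By (4.3) there is a constant $c_1$ such that $v(\psi z)\ge v(z)+1$ whenever $z\in N$ and $v(z)<-c_1$. Replacing $\sigma$ by $\sigma-\psi a$ replaces $\psi a$ by $\psi^2a$. After finitely many such steps we have $v(\psi a)\ge-c_1$. Applying $\psi$ to (4.4) gives $(1-\psi)b_\gamma=(\gamma-1)\psi a$, which forces $v(b_\gamma)\ge-c_1$. By (4.4), the elements $(\gamma-1)a$ are then uniformly bounded.

Write $a=\sum_{\alpha\in\Sigma_s}t^\alpha\varphi^s(a_\alpha)$. By (3.2) and (4.3), each $(q^{\alpha_i}\gamma_{s,i}-1)a_\alpha$ is uniformly bounded. If $p\nmid\alpha_i$, this element has valuation exactly $v(a_\alpha)+1$, by (4.2). So the terms with $\alpha\not\equiv0\bmod p$ are uniformly bounded. The remaining terms sum to $\varphi(\psi a)$. Thus $a$ is uniformly bounded.

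Fix an integer $j\ge c_1+2$. Take the basis of $D$ consisting of the given basis of $D'$ and the image under $\varpi^j\sigma$ of the given basis of $D''$. In this basis, $\Gamma_s$ acts by matrices congruent to $1$ modulo $\varpi^2$. The Frobenius matrix is block triangular, and it and its inverse are uniformly bounded. This proves Step 2.

Applying Step 2 at most $d-1$ times to the collection of Step 1 finishes the proof. ∎

## 5. Algebraicity

Until Theorem 5.6, we assume that $X$ is smooth and proper over $F$. Fix nested covers $U_i''\Subset U_i'\Subset U_i$, and fix $(h,s)$ satisfying Proposition 4.4 for every $U_i$. Call a family $M$ over a finite type $\mathbf F_p$-algebra *controlled* if all the modules $D_{U_i}(M)$ and $D_{U_i}(M^\vee)$ have $(h,s)$-lattices.

**Lemma 5.1.** *There is a closed substack $\mathcal Y\subset\mathcal X$ whose points over finite type rings are the controlled families. For every $M\in\mathcal X(A)$, the ideal $I(A)\subset A$ that defines $\mathcal Y$ is nilpotent.*

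*Proof.* By Proposition 2.3(1), it suffices to consider $A$ of finite type. Let $I(A)$ be the intersection of the kernels of all maps from $A$ to finite type $\mathbf F_p$-algebras over which $M$ becomes controlled. By Lemma 4.3(2), the family $M$ is controlled over $A/I(A)$. By Lemma 4.3(1), it becomes controlled over a finite type $A$-algebra exactly when $I(A)$ maps to zero. Proposition 4.4 shows that $I(A)$ lies in every maximal ideal, so it is nilpotent. ∎

### 5.1. Effectivity

The two cases of the next proposition will give the existence of smooth charts for $\mathcal Y$ and its quasicompactness. In both, $R$ is regarded as a *discrete* ring.

**Proposition 5.2.** *Let $R=\varprojlim R_k$ be one of the following:*

*(a) a complete Noetherian local $\mathbf F_p$-algebra with finite residue field, with $R_k=R/\mathfrak m^k$;*

*(b) a product of finite fields of characteristic $p$, with $R_k$ running over its finite subproducts.*

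*Then every compatible system $M_k\in\mathcal Y(R_k)$ comes from an object of $\mathcal Y(R)$.*

*Proof.* For charts $U'\Subset U$, put $B^+=\varprojlim E^\circ\otimes R_k$ and $B=B^+[1/\varpi]$. The image $Q_j$ of $E^\circ$ in $E'^\circ/\varpi^j$ is finite by Lemma 3.2, so $\varprojlim_kQ_j\otimes R_k=Q_j\otimes R$. We obtain a map
$$B\longrightarrow E'_R\tag{5.1}$$
that commutes with $\varphi$ and $\Gamma$ and carries $B^+$ into $E_R'^+$. Also, $V\otimes R\to\prod_kV\otimes R_k$ is injective for every $\mathbf F_p$-vector space $V$. So identities and congruences in $E'_R$ can be checked over the $R_k$.

We first construct a family over $R$ on $U'=U_i'$, taking $U=U_i$. If $\mathfrak D$ and $\mathfrak D^*$ are $(h,s)$-lattices in $D_U(M_k)$ and its dual, then
$$\langle\mathfrak D,\mathfrak D^*\rangle\subset E^\circ\otimes R_k,\tag{5.2}$$
because the values of the pairing have bounded $\varphi$-orbits.

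*Case (a).* The ring $B^+$ is Noetherian and $\mathfrak m$-adically complete. The ring $\widehat B=\varprojlim E\otimes R_k$ is the $\mathfrak m$-adic completion of $B$, and $\widehat D=\varprojlim D_U(M_k)$ is projective of rank $d$ over it.

Let $\mathfrak D\subset\widehat D$ and $\mathfrak D^*\subset\widehat D^\vee$ be the inverse limits of the smallest $(h,s)$-lattices. The transition maps are surjective by Lemma 4.3(3). So $\mathfrak D$ and $\mathfrak D^*$ generate $\widehat D$ and $\widehat D^\vee$, by Nakayama's lemma. Choose generators $\ell_1,\dots,\ell_r\in\mathfrak D^*$ of $\widehat D^\vee$. By (5.2) they embed $\mathfrak D$ in $(B^+)^r$, so $\mathfrak D$ is finitely generated.

Put $D=\mathfrak D[1/\varpi]$. The map $D\otimes_B\widehat B\to\widehat D$ is surjective. It is injective because its composite to $\widehat B^r$ is injective, by flatness of $\widehat B$. Both $B$ and $D$ are stable under $\varphi$ and the $\psi_\alpha$, so they inherit the decomposition (3.1). Thus $\varphi$ is flat on $B$, and $\varphi^*D\simeq D$.

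We claim that $D$ is projective of rank $d$. Let $J$ be either $\operatorname{Fitt}_d(D)$ or the annihilator of $\operatorname{Fitt}_{d-1}(D)$. We must show $J=B$. Both ideals commute with flat base change, so $\varphi(J)B=J$ and $J+\mathfrak mB=B$. Let $\sigma$ be the endomorphism of $B$ induced by the Frobenius of $R$. For $z\in J$ we have $\varphi(\sigma z)=z^p\in\varphi(J)B$, and applying $\psi$ gives $\sigma z\in J$. Now $J$ contains an element $\varpi^c+y$ with $c\ge 0$ and $y\in\mathfrak mB^+$. It therefore contains all the elements $\varpi^c+\sigma^j(y)$, and these converge $\mathfrak m$-adically to $\varpi^c$. Ideals of $B^+$ are closed, so $\varpi^c\in J$. This proves the claim.

Base change $D$ along (5.1). The $\Gamma$-action on the result is continuous, by the second part of (4.1). By Lemma 3.1 we obtain a family on $U'$ over $R$ that induces the $M_k$.

*Case (b).* We find presentations of uniformly bounded size. Fix a factor $\mathbf F$ of $R$, with module $D$ over $E_{\mathbf F}$ and $(h,s)$-lattices $\mathfrak D\subset D$ and $\mathfrak D^*\subset D^\vee$. Let $\mathfrak E$ be the image of $\mathfrak D\otimes\mathfrak D^*$ in $\operatorname{End}(D)$. Expanding $\varpi^hx$ and $\varpi^h\ell$ by (3.1), for $x\in\mathfrak D$ and $\ell\in\mathfrak D^*$, shows that $\psi(\varpi^{2h}\mathfrak E)\subset\mathfrak E$. With $c=2h+1$, Lemma 4.1(2) gives a finite expression
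$$\varpi^c\,\mathrm{id}=\sum_ax_a\otimes\ell_a,\qquad x_a\in\mathfrak D,\ \ell_a\in\mathfrak D^*.$$
Taking determinants gives $\varpi^{cd}=\sum_{|I|=d}\delta_I$, where $\delta_I=\det(\ell_a(x_b))_{a,b\in I}$ lies in $E^\circ\otimes\mathbf F$. By Cramer's rule, $\delta_I\,\mathrm{id}$ is a sum of $d$ pure tensors from $\mathfrak D\otimes\mathfrak D^*$.

Put $Q=Q_{cd+1}$. Some $\mathbf F$-linear combination $\delta$ of at most $\dim Q$ of the $\delta_I$ has the same image as $\varpi^{cd}$ in $Q\otimes\mathbf F$. After renaming, we have
$$\delta\,\mathrm{id}=\sum_{a=1}^rx_a\otimes\ell_a,\qquad r=d\dim Q,$$
and $r$ does not depend on the factor $\mathbf F$.

Over $E'_{\mathbf F}$, the element $\delta$ is a unit, and $D$ becomes the image of the idempotent matrix $e=\delta^{-1}(\ell_a(x_b))$. For $g=\varphi$ or $g\in\Gamma$, the action of $g$ has matrix $\delta^{-1}(\ell_a(gx_b))$. The inverse of the linearized Frobenius has matrix $\varphi(\delta)^{-1}((\varphi\ell_a)(x_b))$.

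By (5.2), all the numerators have entries in $E^\circ\otimes\mathbf F$. As $\mathbf F$ varies, they and $\delta$ define elements of $B^+$, which we map to $E'_R$ by (5.1). There $\delta\equiv\varpi^{cd}\bmod\varpi^{cd+1}$, so $\delta$ is a unit. The identities that define a $\varphi$-module with commuting $\Gamma$-action hold in each factor, hence over $E'_R$. The same is true of $\det(1+Te)=(1+T)^d$, so the rank is $d$. The action is continuous by (4.1). We again obtain a family on $U'$ over $R$.

*Gluing.* In either case we have families $M'_i\in\operatorname{Loc}(U'_i,R)$ that induce the $M_k$. On the chart $U_i'\cap U_j'$, write the $\varphi$-module of $\operatorname{Hom}(M_i',M_j')$ as a summand of a free one. The gluing isomorphisms of the $M_k$ are compatible $\varphi$-invariant vectors over the $R_k$. By Lemma 4.1(1), they are bounded independently of $k$.

Now apply (5.1) to $U_i''\cap U_j''\Subset U_i'\cap U_j'$. This gives a vector over $R$ on the smaller chart. Checking over each $R_k$, we see that it is a morphism $M_i'\to M_j'$, and that these morphisms are isomorphisms satisfying the cocycle condition. So the $M_i'|_{U_i''}$ glue to a family $M\in\mathcal X(R)$. It lies in $\mathcal Y(R)$ because $I(R)$ maps to zero in every $R_k$. ∎

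### 5.2. Construction of an atlas

By Corollary 3.5, a map from a finite type affine scheme to a closed substack of $\mathcal X$ is representable and of finite presentation. It is smooth if it has the lifting property for small extensions of finite local rings [Stacks, Tag 02HX]. It is *versal* at a closed point $u$ if it has this property for local rings with residue field $k(u)$, centered at $u$.

**Lemma 5.3.** *If $A$ is of finite type and $V=\operatorname{Spec}A\to\mathcal Y$ is versal at $u$, then it is smooth near $u$.*

*Proof.* Let $(A',M')$ be a weakly initial extension in $\mathcal Y$, and put $V'=\operatorname{Spec}A'$. The projection $V\times_{\mathcal Y}V'\to V'$ has the diagonal section $\Delta$ over $V$. By versality it is smooth at $\Delta(u)$. So $\Delta$ extends over some principal open neighborhood $V'_f$ of $u$. This gives a splitting $A_f\to A'_f$ compatible with the families.

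Consider a small extension $C'\to C$, an object of $\mathcal Y(C')$, and a map $A_f\to C$ inducing its reduction. By Proposition 2.3(2), the ring $A\times_CC'$ carries a family. This family lies in $\mathcal Y$, because the ring embeds in $A\times C'$. So this extension receives a map from $(A',M')$. The composite $A_f\to A'_f\to C'$ is the required lift. ∎

**Proposition 5.4.** *The stack $\mathcal Y$ is algebraic and of finite type over $\mathbf F_p$.*

*Proof.* Let $y\in\mathcal Y(\mathbf F)$. Its deformations satisfy the Rim–Schlessinger condition by Proposition 2.3(2), and the tangent space is finite by Theorem 3.4. So $y$ has a versal formal deformation over a complete Noetherian local ring. This deformation is effective by Proposition 5.2(a).

Artin's algebraization theorem ([Art69], [Stacks, Tag 07XH]) says that an effective versal formal object of a limit preserving stack over $\mathbf F_p$ comes from an object over a finite type scheme that is versal at a closed point. By Lemma 5.3, we obtain a smooth map $V_y\to\mathcal Y$ from a finite type affine scheme whose image contains $y$.

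Apply Proposition 5.2(b) to a set of representatives of all points of $\mathcal Y$ over finite fields. By Proposition 2.3(1), the resulting family descends to a finite type subring. So there is a map $T\to\mathcal Y$ from a finite type affine scheme that meets all these points. The preimages in $T$ of the images of the $V_y$ are open and contain every closed point, so finitely many of them cover $T$. The corresponding $V_y$ meet every point of $\mathcal Y$ over a finite field. They therefore form a smooth cover. ∎

**Proposition 5.5.** *There is a Noetherian adic ring $A_\infty$ and a representable smooth surjection $\operatorname{Spf}A_\infty\to\mathcal X$.*

*Proof.* Let $\mathcal Y_k\subset\mathcal X$ be defined by the ideals $I(A)^k$. By Lemma 5.1, every map from an affine scheme to $\mathcal X$ factors through some $\mathcal Y_k$. It suffices to construct smooth surjections $\operatorname{Spec}A_k\to\mathcal Y_k$, with $A_k$ of finite type and $A_k=A_{k+1}/I(A_{k+1})^k$, since $A_\infty=\varprojlim A_k$ then has the required properties. Proposition 5.4 provides $A_1$.

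Given $A_k$, let $A'$ be a weakly initial extension of it in $\mathcal Y_{k+1}$, with kernel $N$. Put $J=I(A')^k\subset N$. The extension $A'/J$ lies in $\mathcal Y_k$. By smoothness of $\operatorname{Spec}A_k\to\mathcal Y_k$, it has a splitting $A_k\to A'/J$ compatible with the families. Set
$$A_{k+1}=A'\times_{A'/J}A_k\subset A',$$
with the family given by Proposition 2.3(2). This is an extension of $A_k$ by $J$ in $\mathcal Y_{k+1}$. It maps to $A'$, so it is also weakly initial. The ideal $I(A_{k+1})^k\subset J$ generates $J$ over $A'=A_{k+1}+N$, and $NJ=0$. Hence $I(A_{k+1})^k=J$.

Every endomorphism $\theta$ of this extension is an automorphism. Indeed $\theta$ respects the family, so $\theta(J)$ generates the ideal $J$. Since $A_{k+1}=\theta(A_{k+1})+J$ and $J^2=0$, we get $\theta(J)=J$. So $\theta$ is a surjective endomorphism of a Noetherian ring, and hence is bijective.

It remains to prove smoothness. Take a small extension $C'\to C$, an object of $\mathcal Y_{k+1}(C')$, and a compatible map $A_{k+1}\to C$. The ring $A^*=A_{k+1}\times_CC'$ carries a family in $\mathcal Y_{k+1}$. The kernel of $A^*\to A_k$ lies in
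$$J\times\bigl(I(C')^k+\ker(C'\to C)\bigr),$$
which has square zero because $2k\ge k+1$. So there is a morphism of extensions $A_{k+1}\to A^*$. Its composite with the projection to $A_{k+1}$ is an automorphism. The projection therefore has a section compatible with the families, and this gives the lift to $C'$. ∎

**Theorem 5.6.** *For every proper rigid space $X$ over $K$, the stack $\mathcal X_{X,d}$ is a Noetherian formal algebraic stack with affine diagonal of finite presentation. Its reduced substack is of finite type over $\mathbf F_p$.*

*Proof.* It is a stack by Proposition 2.3, and Corollary 3.5 describes its diagonal. If $X$ is smooth over $F$, Proposition 5.5 gives a Noetherian affine atlas. The reduced substack is then $\mathcal Y_{\rm red}$ by Lemma 5.1, and it is of finite type by Proposition 5.4.

In general, choose a proper surjection $X'\to X$ with $X'$ smooth and proper over $F$. By $v$-descent, a family on $X$ is a family on $X'$ with an isomorphism over $X'\times_XX'$ satisfying the cocycle condition. Apply Corollary 3.5 to the double and triple fiber products, which are proper. It shows that $\mathcal X_{X,d}\to\mathcal X_{X',d}$ is affine and of finite presentation. So the atlas $\operatorname{Spf}A_\infty$ pulls back to the formal spectrum of an $A_\infty$-algebra topologically of finite type, which is Noetherian. The preimage of $\mathcal Y$ is an algebraic stack of finite type with the same reduced substack as $\mathcal X_{X,d}$. ∎

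## 6. Counting local systems

We finish by counting points. A *Weil $p$-number* is an algebraic number all of whose complex absolute values equal $p^{w/2}$, for a single integer $w$. We write $a_m$ for the number of continuous homomorphisms $\pi_1(X)\to\mathrm{GL}_d(\mathbf F_{p^m})$.

**Theorem 6.1.** *Let $X$ be a connected proper rigid space over $K$, or a smooth connected variety over $K$. Then there are Weil $p$-numbers $\alpha_i$ and integers $n_i$, finite in number, with $a_m=\sum_in_i\alpha_i^m$ for all $m\ge1$.*

*Proof.* We first find an algebraic stack $\mathcal Z$ of finite type over $\mathbf F_p$, with affine diagonal, such that $\mathcal Z(\mathbf F)$ is the groupoid of rank $d$ local systems over $\mathbf F$. In the proper case we take $\mathcal Z=(\mathcal X_{X,d})_{\rm red}$.

For a smooth variety, choose a compactification with simple normal crossings boundary. Consider a boundary component, and let $Q$ be the residue cardinality of its field of constants. The semisimple part of the local monodromy is conjugate to its $Q$th power, so its order divides $Q^{d!}-1$. The order of the unipotent part divides $p^d$. By Abhyankar's lemma, all our local systems therefore extend uniquely to one root stack $\mathcal W$ along the boundary.

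Choose a proper surjection $Y\to\mathcal W$ from a proper scheme. Its fiber powers are proper schemes. As in Theorem 5.6, families on $Y^{\rm an}$ with descent data form a stack that is affine and of finite presentation over $\mathcal X_{Y^{\rm an},d}$. By GAGA and descent of finite étale covers along proper surjections, its reduced substack serves as $\mathcal Z$.

By [Kre99, Proposition 3.5.9], the stack $\mathcal Z$ has a finite stratification by quotients $[Z_j/\mathrm{GL}_{r_j}]$ of algebraic spaces of finite type. Comparing groupoid cardinalities gives
$$\frac{a_m}{\#\mathrm{GL}_d(\mathbf F_{p^m})}=\sum_j\frac{\#Z_j(\mathbf F_{p^m})}{\#\mathrm{GL}_{r_j}(\mathbf F_{p^m})}.$$
By the trace formula and Deligne's theory of weights, $f(p^m)a_m$ is an integral combination of $m$th powers of Weil $p$-numbers, for some product $f$ of polynomials $T^j-1$.

The Hadamard quotient theorem [vdP88] says that an integer sequence that is a quotient of two linear recurrence sequences is itself linearly recurrent. So $a_m$ agrees for large $m$ with an exponential polynomial $g(m)$. The resulting identity for $f(p^m)g(m)$ holds for all $m$, and $f(p^m)\ne0$ for $m\ge 1$, so $a_m=g(m)$ for all $m\ge1$. Finally, group the bases of the exponentials into cosets of $p^{\mathbf Z}$. On each coset, we are dividing an integral Laurent polynomial in $p^m$ by the monic polynomial $f$. So $g$ has constant integer coefficients, and its bases are Weil $p$-numbers. ∎

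## Appendix A. Descent

**Proposition A.1.** *On affinoid perfectoid spaces of characteristic $p$, the presheaf $\mathbb A_N$ is an acyclic $v$-sheaf, and $S\mapsto\Phi(\mathbb A_A(S))$ is a $v$-stack.*

*Proof.* For the first claim we may assume $pN=0$, by exactness. Then $\mathbb A_N$ is a completed direct sum of copies of $\mathcal O$. The Čech complex of $\mathcal O^+$ for a $v$-cover of affinoids is almost exact [Sch17, §8], and this gives exactness for $\mathbb A_N$.

For the second claim we treat successively larger classes of covers. A finite étale cover $S\to S'$ induces a finite étale cover
$$\mathbb A_A(S)\to W_a(S')\otimes_{W_a(S)}\mathbb A_A(S)=\mathbb A_A(S'),$$
where $p^aA=0$. So ordinary descent applies.

Next consider a cover by $S_1=S\langle f\rangle$ and $S_2=S\langle f^{-1}\rangle$, with overlap $S_{12}$. By [KL15, §2.7], finite projective modules glue along a square of Banach rings $B\to B_1,B_2\to B_{12}$ under three conditions:

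- the sequence $0\to B\to B_1\oplus B_2\to B_{12}\to0$ is strict exact;
- the map $B_2\to B_{12}$ has dense image;
- the Berkovich spectra of $B_1$ and $B_2$ cover that of $B$.

For the rings $\mathbb A_A(-)$, the first condition follows from acyclicity, and the second from the density of $S_2$ in $S_{12}$. For the third, a bounded multiplicative seminorm on $\mathbb A_A(S)$ kills $p$ and is at most $1$ on $A$. It restricts to a point of the spectrum of $S$, which lies in one of the two pieces, and so it extends to that piece.

These two kinds of cover generate the étale topology [KL15, §§2.4 and 8.2], so étale descent holds. Lemma 2.1(3) extends it to affinoid pro-étale covers, since the category of descent data is a finite limit.

Every affinoid perfectoid has an affinoid pro-étale cover that is totally disconnected. If $\operatorname{Spa}(S,S^+)$ is totally disconnected, then for any affinoid $v$-cover the map $S^+/\varpi\to S'^+/\varpi$ is faithfully flat [Sch17, §7]. The same is then true of $W_a(S^+)/[\varpi]\otimes A\to W_a(S'^+)/[\varpi]\otimes A$. The Drinfeld–Mathew theorem gives descent for this cover and for all its base changes. Every $v$-cover of affinoids is refined by a composite of covers of the last two kinds. ∎
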